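# Uniqueness of tangent cones for two-dimensional stationary integral varifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a two-dimensional stationary integral varifold has a unique tangent cone at every point, in any codimension and in any smooth Riemannian manifold. There is no assumption of minimality or stability, and none on the multiplicity or singularities of the cone. In Euclidean space we also prove uniqueness at infinity under quadratic area growth, which settles Meeks' unique limit tangent cone conjecture. Both results follow from a Łojasiewicz inequality valid near every two-dimensional stationary integral cone.

## 1. Introduction

A monotonicity formula produces blow-up limits along subsequences, and the basic question is whether the limit depends on the subsequence. For harmonic maps it can: White [W2] gave a stationary example and Hirsch [H] a minimizing one. Both examples use non-analytic targets. The question behind them is whether uniqueness always holds for analytic functionals, the model case being area in Euclidean space. We answer it for two-dimensional area.

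**Theorem A.** *Let $V$ be an integral $2$-varifold in an open subset of $\mathbb R^N$, with generalized mean curvature in $L^p_{\rm loc}$ for some $p>2$. Then $V$ has a unique tangent cone at every point.*

By Nash's embedding theorem, this includes all stationary integral $2$-varifolds in smooth Riemannian manifolds.

**Theorem B.** *Let $V$ be an integral $2$-varifold in $\mathbb R^N$, stationary outside a compact set, with $\|V\|(B_R)\le CR^2$ for $R\ge1$. Then $V$ has a unique tangent cone at infinity.*

Fix a smooth $\chi\ge0$ with integral $1$ and support in $(-\frac12,\frac12)$. Put
$$\ell(V)=\int\chi(\log|x|)\,|x|^{-2}\,d\|V\|.$$
For a cone, this is the length of the link.

**Theorem C.** *For all $N,\Lambda$ there are a finite set $\mathcal L\subset\mathbb R$ and constants $\gamma\in(\frac12,1)$ and $C$ with the following property. If $V$ is an integral $2$-varifold in $\{\frac14<|x|<4\}\subset\mathbb R^N$, with mass at most $\Lambda$ and mean curvature $H\in L^2$, then*
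$$\operatorname{dist}(\ell(V),\mathcal L)\le C\Big(\int\big(|x^\perp|^2+|H|^2\big)\,d\|V\|\Big)^{\gamma}.$$

In particular, the possible densities of the varifolds in Theorem A form a locally finite set depending only on $N$.

### Previous results

Uniqueness for general stationary integral varifolds was known in dimension one, by Allard and Almgren [AA1]. In higher dimensions it holds when one tangent cone has a smooth link of multiplicity one, by Simon [S1], following [AA2]. Results for singular links need multiplicity or structural hypotheses; see [CES] and the account in [L].

In dimension two, uniqueness was known for:

- soap films in $\mathbb R^3$ (Taylor [T]);
- area-minimizing currents (White [W1]) and almost minimizing currents [DSS];
- parametrized stationary varifolds [PR].

Kolář [K] constructed a stationary rectifiable $2$-varifold in $\mathbb R^4$ with several tangent cones at a point. So integrality cannot simply be dropped.

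For properly immersed minimal surfaces in $\mathbb R^3$, Theorem B is a conjecture of Meeks; see [MW] and [MPT, Conjecture 15.14]. It was known for embedded surfaces of finite genus and under the additional hypotheses of Gallagher [G]. Surfaces with the area growth of two planes are treated in [MW] and in the recent preprint [D2].

To my knowledge Theorems A–C are new, even in $\mathbb R^3$. I claim no novelty for their purely one-dimensional consequences; for recent work on geodesic nets see [GN]. Higher dimensions, and harmonic maps into analytic targets, are not settled here.

### Method

Near a plane of multiplicity $Q$, an almost conical varifold linearizes to $Q$ particles whose collisions conserve momentum and energy. Their moment of inertia is a quadratic polynomial, so they all meet at most once unless they coincide (§3).

Conservation of angular momentum carries this information across arbitrarily many scales (§4). An induction on density then shows that, away from boundedly many points of a good sphere, the varifold splits into pieces as flat as the error in the monotonicity formula permits (§5). This gives an almost balanced geodesic net with boundedly many edges (§6), to which real analytic geometry applies (§7).

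The use of the moment of inertia and of splitting into clusters comes from hard-ball dynamics [V, I]. Conserved fluxes are the main tool of [AA1]. The passage from a Łojasiewicz inequality to uniqueness is Simon's [S1]; see [L] for a discrete version.

## 2. Conventions and standard tools

Write $S$ for the unit sphere, $t=\log|x|$, $\omega=x/|x|$, and $\chi_\tau=\tau^{-1}\chi(t/\tau)$. Let $\mu$ be the weight of the varifold under discussion and put $d\hat\mu=|x|^{-2}d\mu$. Its tangent projection is $T$, the ambient gradient is $D$, and $\nabla=TD$.

Unless stated otherwise, a *plane* is a linear $2$-plane, identified with its orthogonal projection. An oriented plane has a unit bivector $\vec P$. We identify bivectors with antisymmetric maps, so that the polar angle $\theta$ of $Px$ satisfies $D\theta=\vec Px/|Px|^2$.

We use the following facts about integral $2$-varifolds with $H\in L^2$.

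* **Perpendicularity** [B, 5.8]. $TH=0$ almost everywhere.
* **Monotonicity** [KS, Appendix A]. Put $\Theta(x,r)=\mu(B(x,r))/\pi r^2$. For $r\le R$ and $0<\beta\le1$,
$$\Theta(x,r)\le(1+\beta)\Theta(x,R)+C\beta^{-1}\int_{B(x,R)}|H|^2.$$
The density is at least $1$ on the support.
* **Compactness and constancy** [A, S2]. If masses are bounded and $\int|H|^2\to0$, limits are stationary and integral, and supports converge locally. A limit supported in a plane has locally constant integer multiplicity.
* **Caccioppoli's inequality** [S2, §22]. For an affine plane $P$,
$$\int_{B_r}|T-P|^2\le C\int_{B_{2r}}\big(r^{-2}\operatorname{dist}(x,P)^2+r^2|H|^2\big).$$

For $0$-homogeneous $f$, the test field $f\zeta(t)x/|x|^2$ gives
$$\int f\zeta'(1-|\omega^\perp|^2)\,d\hat\mu=\int\zeta\big(|x|Df\cdot\omega^\perp-2f|\omega^\perp|^2-f|x|H\cdot\omega^\perp\big)\,d\hat\mu. \tag{2.1}$$
For antisymmetric $A$ and $\tau\le1$, the test field $f\chi_\tau|x|^{-2}Ax$ gives
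$$\Big|\int\chi_\tau\,Df\cdot TAx\,d\hat\mu\Big|\le \frac C{\tau^{2}}\int_{|t|<\tau/2}|f|\,(|x^\perp|+|H|)\,|(Ax)^\perp|\,d\mu. \tag{2.2}$$

**Standing hypothesis.** Through §6, $V$ is an integral $2$-varifold in $\{\frac12<|x|<2\}$ with mass at most $\Lambda$, and
$$\int_{|t|<\tau}\big(|x^\perp|^2+|H|^2\big)\,d\mu\le\frac{\tau\varepsilon^2}{\log^2\varepsilon}\qquad\text{for all }\tau>0. \tag{$*$}$$
The natural error in angles at scale $\rho$ is
$$\eta(\rho)=\varepsilon/\sqrt\rho.$$
The logarithm in $(*)$ is there because thin catenoidal necks can join nearby sheets.

**Pieces.** A *piece* in an open set $\Omega$ is the restriction of $V$ to a relatively open and closed subset of $\operatorname{spt}V\cap\Omega$. We identify a piece with its support. It has mean curvature $H$, so the facts above apply to it. Intersections of pieces are pieces, and test functions can be chosen independently on disjoint pieces.

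By monotonicity, only boundedly many disjoint pieces in $B(x,2\rho)$ meet $B(x,\rho)$. Thus the pieces in $\Omega$ induce a finite algebra of sets on each small ball. It follows that connected components of $\operatorname{spt}V\cap\Omega$ are pieces.

**Sequences.** We usually consider sequences $V_k$ with $\varepsilon_k\to0$ and omit the index. Fix a free ultrafilter on the indices. Limits are taken along it, and statements are asserted for a set of indices belonging to it. This replaces repeated passage to subsequences.

We write $a\lesssim b$ if $\lim a/b<\infty$, $a\ll b$ if $\lim a/b=0$, and $a\approx b$ if $a\lesssim b\lesssim a$. By the usual contradiction argument, an estimate proved for all sequences holds with uniform constants once the small parameters are small enough.

Write $x=(y,z)\in\mathbb R^2\times\mathbb R^{N-2}$ and $\pi x=y$. A sequence $W$ of integral $2$-varifolds is *thin* over a convex open set $U\subset\mathbb R^2$ if, over each compact subset, it is defined, has bounded mass ratios, and satisfies $\int|H|^2\to0$ and $\sup_W|z|\to0$. It converges to $Q$ copies of $U$, and we call $Q$ its *multiplicity*.

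Let $\lambda$, $e_{ij}$, $F_i$ $(i,j=1,2)$ be the images under $\pi$ of the measures $\mu$, $(e_i^\perp\cdot e_j^\perp)\mu$, $(H\cdot e_i^\perp)\mu$. Note that $|\nabla z|^2=|e_1^\perp|^2+|e_2^\perp|^2$. Horizontal test fields give
$$\partial_i\lambda=\sum_j\partial_je_{ij}+F_i. \tag{2.3}$$

The next estimate is a known consequence of Lipschitz approximation [B, BDD]. We include a proof in the spirit of [DGS].

**Lemma 2.1.** *For a thin sequence and $U'\Subset U''\Subset U$,*
$$|\lambda-Q\,dy|(U')\lesssim \mathcal E:=\int_{\pi^{-1}U''}(|\nabla z|^2+|H|^2)\,d\mu.$$

*Proof.* Let $\lambda_\sigma=\lambda*\varphi_\sigma$ be radial mollifications, and fix a small $\sigma_0$. Then $\lambda_{\sigma_0}\to Q$ uniformly near $\overline{U'}$. The function $\varphi_\sigma-\varphi_{\sigma_0}$ is the divergence of a smooth truncation of $y/(2\pi|y|^2)$. By (2.3) and the weak $(1,1)$ bound for maximal singular integrals [St], the open set
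$$O=\{y\text{ near }\overline{U'}:\ \sup_{\sigma<\sigma_0}|\lambda_\sigma(y)-Q|>\tfrac12\}$$
has area $\lesssim\mathcal E$.

If $y\in O\cap U'$ and $r=\operatorname{dist}(y,O^c)$, a nearest point of $O^c$ shows that $\lambda(B_{5r}(y))\le Cr^2$. Vitali's lemma gives $\lambda(O\cap U')\lesssim\mathcal E$.

Off $O$, the measure $\lambda$ has a density, and $Q$ is a nearest integer to it. By the area formula, this density differs from an integer by at most $C$ times the density of $e_{11}+e_{22}$. ∎

**Lemma 2.2.** *Let $\varepsilon^2\ll\rho\lesssim1$ and $\eta=\eta(\rho)$. Let $W$ be a piece in a neighbourhood of width $\approx\rho$ of an arc of $P\cap S$ of length $\lesssim\rho$. Suppose $W$ lies within $O(\eta\rho)$ of $P$ and has multiplicity $Q$. Let $\psi(\theta)$ be supported in the arc, with $|\psi|+\rho|\psi'|\lesssim1$. Let $\tau_0\approx\rho$ be small relative to that width. Then*
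$$\int_W\psi\chi_\tau\,d\hat\mu=Q\int\psi\,d\theta+O(\varepsilon^2)\qquad(0<\tau\le\tau_0). \tag{2.4}$$
*If $f=f(\theta)$, $f'=\psi/\rho$, $|A|\le1$ and $\alpha=\langle A,\vec P\rangle$, then*
$$\int_W\chi_{\tau_0}Df\cdot TAx\,d\hat\mu=Q\alpha\int f'\,d\theta+O\big(\eta^2+\eta|A-\alpha\vec P|\big). \tag{2.5}$$

*Proof.* Caccioppoli gives $\int|T-P|^2\lesssim\eta^2\rho^2$. For $\tau=\tau_0$, replace $|x|$ by $|Px|$ and apply Lemma 2.1. The error is $O(\eta^2\rho)=O(\varepsilon^2)$.

For smaller $\tau$, use (2.1) with $\zeta'=\chi_\tau-\chi_{\tau_0}$. Since $|D\psi\cdot\omega^\perp|\lesssim\rho^{-1}|T-P||\omega^\perp|$, all errors are $O(\varepsilon^2)$ by $(*)$.

Finally, (2.5) follows from (2.4) and
$$D\theta\cdot TAx=\alpha+O\Big(|T-P|^2+|A-\alpha\vec P|\big(|T-P|+\operatorname{dist}(x,P)\big)\Big).\qquad∎$$

## 3. Linearization near a multiple plane

Call a thin sequence *$\eta$-invariant* if $0<\eta\to0$ and there are $0<\kappa\to0$ such that $\xi=e_1+\kappa x$ satisfies
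$$\int\big(|\xi^\perp|^2+|H|^2\big)\,d\mu\lesssim\tilde\eta^2,\qquad\tilde\eta:=\eta/|\log\eta|,$$
over compact subsets of $U$. An affine plane is *admissible* if it contains the zero of $\xi$. The admissible planes near $\mathbb R^2$ are the graphs $z=b(1+\kappa y_1)+vy_2$.

Our main example is a piece within $o(\rho)$ of a plane through $p\in S$, rescaled about $p$ by $\rho$, where $\varepsilon^2\ll\rho\ll1$. Then $e_1=p$, $\kappa=\rho$ and $\eta=\eta(\rho)$. Admissible planes are the original linear planes.

Rescaling further about a point of $U$ by $\sigma$, with $\eta\ll\sigma\le1$, gives an $(\eta/\sigma)$-invariant sequence after a small rotation of $\mathbb R^2$.

**Lemma 3.1 (blow-up).** *Let $W$ be $\eta$-invariant with multiplicity $Q\ge1$. Suppose $|z|\lesssim a$ on $W$ over compact sets, where $\eta\ll a\ll1$. Under $(y,z)\mapsto(y,z/a)$, the weights converge to $dy\otimes\sum_{i=1}^Q\delta_{h_i(y_2)}$, and the supports converge locally to the union of these graphs. The $h_i$ are Lipschitz, and their mean $\bar h$ is affine. For a constant $E$,*
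$$\sum|h_i'|^2=E\ \text{ a.e.},\qquad I''=2E,\quad\text{where } I=\sum|h_i|^2. \tag{3.1}$$
*If $\int|T-P'|^2=o(a^2)$ over some disc, for some planes $P'$, then all $h_i-\bar h$ are constant.*

*Proof.* Caccioppoli gives $\int|\nabla z|^2\lesssim a^2$ locally. Since $|e_1^\perp|\lesssim|\xi^\perp|+\kappa|\nabla z|+\kappa|z|$, we also have $\int|e_1^\perp|^2=o(a^2)$. Fix a cutoff $0\le\varphi\le1$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$.

*Step 1: decay of the tilt.* For $y^0$ in a compact set, let $\mathcal E(\sigma)=\int_{|y-y^0|<\sigma}|\nabla z|^2$. We claim that, for a fixed small $\sigma_0$,
$$\mathcal E(\sigma)\lesssim a^2\sigma^{1/2}+\tilde\eta^2\qquad(a\le\sigma\le\sigma_0). \tag{3.2}$$

Centre the coordinates at $y^0$, with $e_1$ parallel to $\xi(y^0,0)$. Then $e_{11}(B_\sigma)\lesssim\tilde\eta^2+a^2\sigma^2$. The curl of (2.3) is
$$\partial_1\partial_2e_{22}=\partial_1\partial_2e_{11}+(\partial_2^2-\partial_1^2)e_{12}+\partial_2F_1-\partial_1F_2.$$
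Test this with $\alpha(y_1)\alpha(y_2)$, where $\alpha$ has compact support and
$$\alpha'(u)=\varphi(u/\vartheta\sigma)-4\vartheta\varphi(4u/\sigma).$$
The product $\alpha'(y_1)\alpha'(y_2)$ is supported in $B_\sigma$ and is at least $1_{B_{\vartheta\sigma}}-8\vartheta$. Young's inequality, applied to the terms $e_{12}$ and $F_i$, gives
$$\mathcal E(\vartheta\sigma)\le9\vartheta\,\mathcal E(\sigma)+C_\vartheta(\tilde\eta^2+a^2\sigma^2).$$
Iteration with a fixed small $\vartheta$ proves (3.2).

*Step 2: convergence of supports.* Let $(y^0,z^0)\in W$ and fix $\beta\in(0,1)$. Put
$$\Phi_\sigma=\varphi(|y-y^0|/\sigma)\,\varphi(|z-z^0|/\beta a),\qquad g(\sigma)=\sigma^{-2}\int\Phi_\sigma\,d\mu.$$
Monotonicity gives $g(\beta a)\ge3$. For $\sigma\ge\beta a$, the test field $\Phi_\sigma\cdot(y-y^0)$ gives
$$|\sigma g'(\sigma)|\lesssim\sigma^{-2}\mathcal E(2\sigma)+\tilde\eta^2+(\beta a)^{-1}\mathcal E(2\sigma)^{1/2}.$$
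Integrate, using (3.2) and $\tilde\eta|\log a|\le\eta\ll a$. For fixed small $\sigma$ we obtain
$$g(\sigma)\ge3-C\sigma^{1/4}/\beta-o(1).$$

Let $\mathfrak m$ be the limit of the rescaled weights and $\Sigma$ the limit of their supports. Taking $\beta=C\sigma^{1/4}$ shows that
$$\mathfrak m\big(\bar B_{2\sigma}(y)\times\bar B_{2C\sigma^{1/4}}(z)\big)\ge\sigma^2\qquad\text{for }(y,z)\in\Sigma.$$
Hence $\Sigma=\operatorname{spt}\mathfrak m$. Since $\pi_\#\mathfrak m=Q\,dy$, every fibre of $\Sigma$ is finite.

Over a small disc about any $y$, the varifold $W$ is therefore a sum of pieces, one near each point of the fibre. Each has a positive integer multiplicity. So $\mathfrak m=dy\otimes\sum\delta_{h_i(y)}$ for a continuous unordered $Q$-tuple $h$. The test fields $\psi(y,z/a)e_1$ show that $h$ depends only on $y_2$.

*Step 3: limit equations.* For a vertical vector $v$, the test field $\psi(y)v-(z\cdot v)D\psi$ shows that $\bar h$ is affine.

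For affine $l(y)$ put $u=\frac12|z-al|^2$. The test field $\psi Du-uD\psi$ gives
$$\lim a^{-2}\pi_\#\big(|\nabla(z-al)|^2\mu\big)=\tfrac12\Delta\sum|h_i-l|^2. \tag{3.3}$$
Thus $I_0=\sum|h_i-\bar h|^2$ is convex. Also $\nu:=\lim a^{-2}e_{22}=\frac12I''$, and in particular $\partial_1\nu=0$.

By Lemma 2.1, $w=\lim a^{-2}(\lambda-Q\,dy)$ exists as a signed measure. Equation (2.3) gives $\partial_1w=0$ and $\partial_2(w-\nu)=0$. Therefore
$$\nu-w=\tfrac12E\,dy\quad\text{for a constant }E. \tag{3.4}$$

*Step 4: conservation of energy.* We prove by induction on $Q$ that $h$ is Lipschitz and
$$2w=\nu=\sum|h_i'|^2\,dy. \tag{3.5}$$

On the interior of $\{I_0=0\}$, the varifold lies within $o(a)$ of the graph of $a\bar h$. Projection onto this graph changes $y$ by $o(a^2)$. Caccioppoli and Lemma 2.1, applied over this graph, give $w=\frac12Q|\bar h'|^2dy$. Also $\nu=\frac12I''=Q|\bar h'|^2dy$. So (3.5) holds there. This includes the case $Q=1$.

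On $\{I_0>0\}$, the varifold is locally a sum of pieces of smaller multiplicity, and (3.5) holds by induction.

The set $\{I_0=0\}$ is an interval. Hence, outside at most two values of $y_2$, (3.4) and (3.5) give $\sum|h_i'|^2=E$ and $\nu=E\,dy$. By continuity $h$ is Lipschitz, and on an interval it has a Lipschitz labelling. At the exceptional values $I_0$ therefore vanishes to second order, so $I''$ has no atom there. This proves (3.5) and (3.1).

For the last assertion, Caccioppoli shows that $P'$ is the graph of $a(l+o(1))$ for a linear $l$. By (3.3), $I_0+Q|\bar h-l|^2$ is harmonic on the disc. Hence the constant $\frac12I_0''=\sum|h_i'-\bar h'|^2$ is zero. ∎

We record two consequences of (3.1).

**(C1)** The function $I_0$ is a nonnegative polynomial of degree at most two. Unless it vanishes identically, there is at most one value of $y_2$ at which all the $h_i$ coincide.

**(C2)** If $h$ is defined on $(0,\infty)$ and $|h_i|\le Cy_2$, then $h_i=y_2v_i$ with constant $v_i$. Indeed $I=Ey_2^2$, so
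$$\sum|h_i-y_2h_i'|^2=I-y_2I'+Ey_2^2=0.$$

**Lemma 3.2 (doubling).** *Let $W$ be $\eta$-invariant, let $B\Subset U$ be a disc, and let $U'\Subset U$. Then*
$$\sup_{W\cap\pi^{-1}U'}|z|\lesssim\eta+\sup_{W\cap\pi^{-1}B}|z|.$$

*Proof.* By chaining discs and scaling, assume $\bar B_3\subset U$ and put
$$G(r)=\eta+\sup\{|z|:(y,z)\in W,\ |y|\le r\}.$$
It suffices to exclude $G(2)\gg G(1)$. Note that $G(3)\to0$.

Put $b_j=2^jG(1)$. Let $r_j$ be the first $r\in[1,3]$ with $G(r)\ge b_j$, or $3$ if there is none. Put $\sigma_j=r_{j+1}-r_j$. If $G(2)\gg G(1)$, there are $j_0\to\infty$ with $r_{j_0}\le2$ and $\sigma_{j_0}\to0$.

Let $j\ge j_0$ be the first index with
$$\sigma_{j+1}>\tfrac12\sigma_j+\sqrt{b_j}.$$
Until this happens, the $\sigma_i$ with $i\ge j_0$ sum to at most $2\sigma_{j_0}+C\sqrt{G(3)}=o(1)$. Since $r_i=3$ eventually, $j$ exists. Moreover $r_{j+1}\le2+o(1)$ and $\sigma:=\sigma_j+\sqrt{b_j}\to0$.

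Choose $(y^0,z^0)\in W$ with $|y^0|=r_{j+1}$ and $|z^0|\ge2b_j-\eta$. Rescale about $(y^0,0)$ by $\sigma$, and put $a=b_j/\sigma$. Then $\eta/\sigma\ll a\ll1$.

Since $\sigma_{j+1}>\sigma/2$, Lemma 3.1 applies on an open half-plane containing $0$, with $|h_i|\le4$. The polynomial $I$ is bounded on an unbounded interval. So $E=0$ and $h$ is constant. But $\max|h_i(0)|\ge2$, whereas $|h_i|\le1$ on the half-plane coming from $B_{r_j}$. This is a contradiction. ∎

**Lemma 3.3.** *Let $W$ be $\eta$-invariant and let $U'\Subset U$ be convex and open.*

**(a)** *Either $W$ lies within $O(\eta)$ of one admissible plane over compact sets, or Lemma 3.1 applies over a suitable admissible plane, with some $a\gg\eta$, and gives $I_0\not\equiv0$.*

**(b)** *Every open interval of $y_2$-values of $U'$ contains a fixed open interval $J$ such that, over $U'\cap\{y_2\in J\}$, $W$ is a sum of pieces each within $O(\eta)$ of an admissible plane.*

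**(c)** *Suppose $b\ge\eta$ and $\int|T-P'|^2\le b^2$ over a fixed disc. Then, over $U'$, $W$ is a sum of at most $Q$ pieces of positive multiplicity. Each lies within $O(b)$ of an admissible plane $P_i$ with $|P_i-P'|\lesssim b$. In particular, $\int|T-P'|^2\lesssim b^2$ over compact subsets of $U$.*

*Proof.* We may assume $Q\ge1$.

(a) Choose an admissible plane minimizing the maximal distance $a$ from $W$ over a fixed disc. A rotation about the zero of $\xi$, tending locally to the identity, makes it the reference plane. By Lemma 3.2, $|z|\lesssim a+\eta$ over compact sets. If $a\gg\eta$, apply Lemma 3.1. Were $I_0\equiv0$, some admissible plane would be within $o(a)$ of $W$, contrary to minimality.

(b) Induct on $Q$. The first alternative in (a) gives the conclusion. In the second, (C1) gives a subinterval over which $W$ splits into pieces of smaller multiplicity.

(c) Induct on $Q$ again. If $a\lesssim b$, use one piece; Caccioppoli gives $|P_1-P'|\lesssim b$. If $a\gg b$, the $h_i-\bar h$ are constant and not all zero. So $W$ splits into pieces of smaller multiplicity over any relatively compact convex subdomain. ∎

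## 4. Propagation across scales

We return to the original coordinates. For $q\in S$, a piece is *$K$-split* in $B(q,\rho)$ if there it is a finite sum of pieces, each within $K\varepsilon\sqrt\rho$ of a plane. This is automatic if $\rho\le K^2\varepsilon^2$.

**Lemma 4.1.** *If $W$ is $K$-split in $B(q,\rho)$, it is $K'$-split in $B(q,\rho')$ for all $\rho'\le\rho$, where $K'=K'(K,N,\Lambda)$.*

*Proof.* We claim that there are $\vartheta,\delta>0$ such that $K$-split in $B(q,\rho)$ implies $K$-split in $B(q,\vartheta\rho)$, provided $K^{-1}$, $K\eta(\rho)$ and $\rho$ are at most $\delta$.

Consider a sequence with $\delta\to0$ and one of the flat pieces meeting $B(q,\vartheta\rho)$. Centre at a nearest point of its great circle, and apply Lemma 3.1 with $a=K\eta(\rho)$. We have $|h_i|\le1$ on $(-\frac12,\frac12)$, so (3.1) bounds the Lipschitz constant of $h$ in terms of $Q\le C(\Lambda)$.

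In $B(q,\vartheta\rho)$, the piece is therefore within $C\vartheta a\rho$ of $Q$ planes. Grouping overlapping neighbourhoods gives pieces each within $C'\vartheta a\rho$ of one plane. The claim follows if $C'\vartheta<\sqrt\vartheta$.

Increase $K$ so that we can start with $K^{-1},\rho\le\delta$. Iterate until $K\eta(\rho')>\delta$. Below that scale every piece is $(K/\delta)$-split. ∎

For $p\in S$ and fixed $0<c\le\frac12$, put
$$\mathcal A_c(r,R)=\{x:\ r<|x-p|<R,\ \ \big||x|-1\big|<c|x-p|\}.$$
A piece $W$ in $\mathcal A_c(r,R)$ is a *$\delta$-strand* if $R\le\delta$, $\eta(r)\le\delta$, and
$$\operatorname{dist}(x,P^+)\le\delta|x-p|\quad\text{on }W$$
for some half-plane $P^+$ bounded by $\mathbb Rp$. For small $\delta$ it has a multiplicity $Q$, the same at all scales. A *strand* is a sequence of $\delta$-strands with $\delta\to0$. Define
$$\mathbf E(s,P')^2=s^{-2}\int_{W\cap\mathcal A_{c/2}(s/2,2s)}|T-P'|^2\,d\mu.$$

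**Proposition 4.2 (conservation of tilt).** *There are $\delta$ and $C$, depending on $c,N,\Lambda$, such that every $\delta$-strand satisfies*
$$C^{-1}\le\frac{\mathbf E(s',P')+\eta(s)}{\mathbf E(s,P')+\eta(s)}\le C$$
*for every plane $P'$ and all $4r\le s\le s'\le R/4$.*

The point is that $C$ does not depend on $s'/s$.

*Proof.* We may assume that $Q\ge1$ and that $P'$ is close to the plane of $P^+$; otherwise the assertion is immediate. Orient all planes away from $p$.

By the uniform form of Lemma 3.3(b), at each scale $s$ there is a rectangle, which we call a *gate*, over which $W$ is a sum of pieces within $Cs\eta(s)$ of planes. In coordinates rescaled by $s$, the gate is $\{|y_1|<c/4,\ y_2\in J\}$, with $J\subset(1,\frac32)$ and $|J|\ge1/C$. List its planes with multiplicity as $P_1(s),\dots,P_Q(s)$, and put
$$\mathbf F(s)^2=\sum_i|\vec P_i(s)-\vec P'|^2=2Q-2\sum_i\langle\vec P_i(s),\vec P'\rangle.$$

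Write $\eta=\eta(s)$. Caccioppoli and Lemma 3.3(c) show that $\mathbf F(s)+\eta$ is comparable to $\mathbf E(s,P')+\eta$. They also show that these quantities at neighbouring scales are comparable, and that they control the normalized tilt between neighbouring gates.

Apply (2.2) with $A=\vec P'$ and $\tau$ a small fixed multiple of $s$. Take $f=1$ between the gates at scales $s$ and $2s$, and $f=0$ beyond them. On each flat piece in a gate, let $f$ be a step function of that piece's polar angle.

Since $|(Ax)^\perp|\le C|T-P'|$, the right side of (2.2) is at most $C\eta(\mathbf F(s)+\eta)$. Evaluating the left side by (2.5) gives
$$|\mathbf F(2s)^2-\mathbf F(s)^2|\le C\eta(\mathbf F(s)+\eta).$$
Hence $|\mathbf F(2s)-\mathbf F(s)|\le C\eta(s)$. These errors form a geometric series, which proves the proposition. ∎

Let $u(x)$ be the unit vector in the direction of $x-(x\cdot p)p$. Say that $W$ is *conical to order $a$ at scale $s$* if, on compact subsets of the rescaled domain, it is within local Hausdorff distance $o(a)$ of a fixed finite number of half-planes bounded by $\mathbb Rp$. We require their directions to be mutually $\gtrsim a$ apart.

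**Lemma 4.3 (no drift).** *Let $W$ be a piece in $\mathcal A_c(r,R)$, with $R\ll1$ and $\eta(r)\lesssim a\lesssim1$. Suppose $W$ is conical to order $a$ at every scale $r\ll s\ll R$. Let $r\ll r'\le R'\ll R$, and let $u_i$ be the directions at scale $r'$. Then*
$$\min_i|u(x)-u_i|=o(a)\quad\text{uniformly on }W\cap\mathcal A_{c/2}(r',R').$$
*In particular, $W$ is there a sum of strands, one for each $u_i$.*

*Proof.* Fix $\beta>0$ so small that $|u_i-u_j|>10\beta a$ for $i\ne j$, and that $2\beta a$ is less than the $\delta$ of Proposition 4.2. Suppose that the minimum exceeds $\beta a$ somewhere. Let $s$ be the infimum of $|x-p|$ over such points, and let $u'_j$ be the directions at scale $s$.

Looking at radius $s/2$ shows that
$$\min_i|u_j'-u_i|\le(\beta+o(1))a\quad\text{for every }j.$$
By the choice of $s$, equality holds for some $j$. Thus, in $\mathcal A_{c/2}(r'/4,4s)$, $W$ is a sum of $\delta$-strands $W_i$ about the planes $P_i=\operatorname{span}(p,u_i)$.

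By Caccioppoli, $W_i$ has tilt $o(a)$ relative to $P_i$ at scale $r'$. Since $\eta(r')\ll a$, Proposition 4.2 gives the same at scale $s$.

At scale $s$, however, the piece near $u_j'$ has mass $\gtrsim s^2$ and tilt $o(a)$ relative to $\operatorname{span}(p,u_j')$. Hence $\min_i|u_j'-u_i|=o(a)$ for every $j$, a contradiction. ∎

## 5. The structure theorem

A piece $W$ is *$K$-resolved* on $Y\subset S$ if there is $Z\subset S$, with $1\le\#Z\le K$, such that $W$ is defined and $K$-split in $B(q,\rho)$ whenever
$$q\in Y,\qquad 0<\rho\le\operatorname{dist}(q,Z)/K.$$
A sequence is *resolved* if it is $K$-resolved for a fixed $K$. This property is preserved by finite unions of the sets $Y$ and by finite sums of pieces.

**Theorem 5.1.** *There are $\varepsilon_0$ and $K$, depending only on $N,\Lambda$, such that $(*)$ with $\varepsilon\le\varepsilon_0$ implies that $V$ is $K$-resolved on $S$.*

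We use the following diagonal principle.

**(D)** Let the sets $Y_L$ decrease in $L$. If $W$ is resolved on $Y_L$ for every sequence $L\to\infty$, then it is resolved on $Y_L$ for some fixed $L$.

To see this, let $L_k$ be the largest integer $L\le k$ for which $W_k$ is not $L$-resolved on $Y_L$. If the conclusion fails, then $L_k\to\infty$, contradicting the hypothesis.

Given a centre $p$, write $[s,s']$ for $\{q\in S:s\le|q-p|\le s'\}$. A piece in $\mathcal A_c(r,R)$ is *locally resolved* if it is resolved on $[s,2s]$ whenever $r\ll s\ll R$. It is *fully resolved* if it is resolved on $[r',R']$ whenever $r\ll r'\le R'\ll R$.

**Lemma 5.2.** *Suppose all strands of multiplicity less than $Q$ are fully resolved. Then every locally resolved strand of multiplicity $Q$ is fully resolved.*

*Proof.* Assume $Q\ge1$ and fix $r\ll r'\le R'\ll R$. Let $P'$ minimize $\mathbf E(R',\cdot)$. Put
$$a=\mathbf E(R',P')+\eta(R')\ll1,\qquad s_1=\max(r',\varepsilon^2/a^2)\le R'.$$
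Proposition 4.2 gives
$$\mathbf E(s,P')\lesssim a+\eta(s)\quad(r'\le s\le R'),\qquad \min_{P}\mathbf E(s,P)\gtrsim a\quad(s_1\ll s\le R'). \tag{5.1}$$

By Lemma 3.3(c), at each scale $s\in[s_1,R']$ the strand is a sum of at most $Q$ pieces. Each lies within $Cas$ of a plane making angle at most $Ca$ with $P'$. Let $P''$ be one of these planes at scale $s_1$, and let $z$ be the projection onto $(P'')^\perp$.

On each piece, $z$ oscillates by at most $Cas$. Each piece has positive multiplicity, so it meets the neighbouring annuli. Summing over dyadic scales gives a set $F\ni0$ of at most $Q$ points such that
$$\operatorname{dist}_{\rm Haus}\big(z(W\cap\mathcal A_{c/2}(s/2,2s)),F\big)\le Cas\qquad(s_1\le s\le R'). \tag{5.2}$$
Put $d=\operatorname{diam}F$ and $s_2=\min(R',s_1+d/a)$.

Intervals of bounded ratio are resolved by hypothesis. By (D), it remains to resolve $[s',s'']$ in three cases.

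*Case 1: $r'\ll s'\le s''\ll s_1$.* Here $a\le\eta(s)$. By (5.1) and Lemma 3.3(c), $W$ is split at each scale. Lemma 4.1 shows that $Z=\{p\}$ works.

*Case 2: $s_1\ll s'\le s''\ll s_2$.* Choose $s''\ll s'''\ll s_2$, so that $as'''\ll d$. The set $F$ divides into two nonempty parts at distance at least $d/Q$. By (5.2), $W$ is a sum of two strands of smaller multiplicity in $\mathcal A_{c/2}(s_1,s''')$. Both are fully resolved.

*Case 3: $s_2\ll s'\le s''\ll R'$.* Now (5.2) gives $|z|\le Ca|x-p|$ at all scales between $s_2$ and $R'$. Move the centre to a nearest point of $S\cap P''$. This moves it by $O(s_1)$, which is harmless after decreasing $c$.

At every scale $s_2\ll s\ll R'$ we have $\eta(s)\ll a$. Lemma 3.1 and (C2) show that $W$ is conical to order $a$. It has at least two directions: otherwise Caccioppoli and Lemma 3.3(c) would contradict the lower bound in (5.1).

Apply Lemma 4.3 on a larger interval of scales, whose endpoints are $\ll s'$ and $\gg s''$. It splits $W$ into strands of smaller multiplicity, and these are fully resolved. ∎

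*Proof of Theorem 5.1.* Let $W$ be a piece in $B(p,\rho)$, with $p\in S$ and $\varepsilon^2\ll\rho\ll1$. Its rescaled limit is stationary and integral. By $(*)$, it is invariant under translation in the direction $\lim p$.

A stationary integral cone with this invariance consists of half-planes with directions $u_i$ and integer multiplicities $Q_i$, where $\sum Q_iu_i=0$. Its density is $m=\frac12\sum Q_i$. Each $Q_i$ is at most $m$, with equality only if the cone is a plane. In particular, all densities of our limits lie in $\frac12\mathbb Z$.

Call a sequence $q\in S$ *good at scale $s$* if $W$ is resolved on $S\cap B(q,cs)$ for some fixed $c>0$. By compactness, $W$ is resolved on any set of diameter $\lesssim s$ all of whose sequences of points are good at scale $s$. We prove the following by induction on $m\in\{0,\frac12,1,\dots\}$.

> $(B_m)$ If the limit of $W$ at $p$ and scale $\rho$ has density at most $m$ at the origin, then $p$ is good at scale $\rho$.

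The case $m=0$ is trivial. Assume $(B_{m-1/2})$. Then strands of multiplicity less than $m$ are locally resolved. By Lemma 5.2 and induction on multiplicity, they are fully resolved.

Let the density be exactly $m$. For $q\in S$ with $|q-p|\ll\rho$, define
$$r(q)=\inf\{r\in[\varepsilon^2,\rho/2]:\ \Theta_W(q,r)\ge m-\tfrac14\}.$$
Then $r(q)\ll\rho$. If $r(q)\ll s\ll\rho$, the limit at $q$ and scale $s$ has all central mass ratios between $m-\frac14$ and $m$. Its density is therefore $m$, and it is a cone.

**Claim.** *Let $r(q)\ll s\ll\rho$. Suppose that $|q'-q|\lesssim s$ and that $q'$ is not good at scale $s$. Then there is $\tilde q\in S$ with $|\tilde q-q'|\ll s$ such that*
$$r(\tilde q)\ll r(q'')\quad\text{whenever }|q''-q'|\approx s.$$

Suppose first that the cone is not a plane. Points off its axis have density at most $m-\frac12$. They are good, and they satisfy $r(\cdot)\gtrsim s$ by monotonicity. So $|q'-q|\ll s$, and $\tilde q=q$ works.

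Suppose next that the cone is a plane of multiplicity $m$. Points off the plane are good and satisfy $r(\cdot)\gtrsim s$. Apply Lemma 3.3(a) over $\mathbb R^2$. Its first alternative, with Lemma 4.1, would make $q'$ good. So we obtain $a\gg\eta(s)$ and a blow-up with $I_0\not\equiv0$.

Near a point where $I_0>0$, $W$ is a sum of pieces of multiplicity at most $m-1$, at mutual distance $\gtrsim as$. Such a point is good and satisfies $r(\cdot)\gtrsim as$. Thus $q'$ lies over the unique zero $y_2^0$ of $I_0$.

Take $\tilde q\in S$ with rescaled coordinates $(o(1),y_2^0,a\bar h(y_2^0))$. Over a rescaled disc of radius $\sqrt a$ about it, the height of $W$ relative to $\tilde q$ is some $w\ll a$. Choose $\sigma$ with $w+\varepsilon^2/s\ll\sigma\ll a$.

At all rescaled radii between $\sigma$ and $1$, the piece is thin about $\tilde q$. Its integer multiplicity cannot change between consecutive dyadic radii, so it remains $m$. Hence $r(\tilde q)\le\sigma s\ll as$. This proves the claim.

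Suppose now that $p$ is not good at scale $\rho$. By (D), there is $R$ with $r(p)\ll R\ll\rho$ such that $W$ is not resolved on $S\cap B(p,R)$. Some $q'$ in this ball is then not good at scale $R$.

Choose $q\in S\cap B(p,2R)$ minimizing $r(\cdot)$ up to a factor of two, and put $r=r(q)\ll R$. The claim forces $|q-q'|\ll R$. So $q$ is not good at scale $R$ either. We obtain a contradiction by resolving a ball about $q$.

Let $r\ll s\ll R$. Every point at distance $\approx s$ from $q$ is good at scale $s$, since otherwise the claim would contradict the choice of $q$. So $W$ is locally resolved in $\mathcal A_{1/2}(r,R)$, centred at $q$.

By Lemma 4.3 with $a=1$, on every interior range of scales $W$ is a sum of strands of multiplicity at most $m$. These are fully resolved by Lemma 5.2. By (D), $W$ is resolved on $[Lr,R/L]$ for a fixed $L$.

It is also resolved on $S\cap B(q,Lr)$. If $r\lesssim\varepsilon^2$, this is automatic. Otherwise the choice of $q$ gives $\Theta_W(q'',r/4)<m-\frac14$ for all $q''$ in that set, and $(B_{m-1/2})$ applies. Thus $q$ is good at scale $R$. This contradiction proves $(B_m)$.

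All densities are bounded in terms of $\Lambda$. So $V$ is resolved on $S\cap B(p,\rho)$ for every $p$ and every $\rho\ll1$. By (D) and compactness of $S$, it is resolved on $S$. This holds for every sequence with $\varepsilon\to0$, and the theorem follows. ∎

## 6. An almost balanced finite net

A *net* $G$ is a finite list of oriented great-circle arcs $e$, each of length at most $2$. The arc $e$ runs from $p_e$ to $q_e$ in the oriented plane $\vec P_e$. Let $L(G)$ be the total length. For $\phi:S\to\Lambda^2\mathbb R^N$ put
$$\partial G(\phi)=\sum_e\langle\vec P_e,\phi(q_e)-\phi(p_e)\rangle.$$
Let $\|\partial G\|$ be the supremum of $\partial G(\phi)$ over all $\phi$ with $|\phi(x)-\phi(x')|\le|x-x'|^{2/3}$.

**Proposition 6.1.** *If $(*)$ holds with $\varepsilon$ small, there is a net $G$ with at most $C$ arcs such that*
$$|L(G)-\ell(V)|\le C\varepsilon^{3/2},\qquad\|\partial G\|\le C\varepsilon.$$
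*Here $C=C(N,\Lambda)$.*

*Proof.* Take $Z$ from Theorem 5.1, and let $d(x)$ be the spherical distance from $x/|x|$ to $Z$. Put $\rho_j=4\cdot2^{-j}$ and $\eta_j=\eta(\rho_j)$ for $0\le j\le n$, where $\rho_n$ is comparable to $\varepsilon^{3/2}$. Then $\eta_j\le C\varepsilon^{1/4}$ and $n\le C|\log\varepsilon|$.

*Step 1: sheets.* Fix a small $c>0$. Let $\mathcal W_j$ consist of the components of the support in
$$\{\rho_j/8<d<8\rho_j,\ |t|<4c\rho_j\}$$
that meet $\{\rho_j/4\le d\le4\rho_j,\ |t|\le2c\rho_j\}$. There are at most $C$ of them. We claim that each $W\in\mathcal W_j$ lies within $C\eta_j\rho_j$ of one plane $P_W$.

Cover the region by boundedly many balls of radius comparable to $\rho_j$, such that $V$ is split in their fourfold enlargements. Suppose two of the resulting flat pieces share a point in the smaller balls. Their intersection is a piece of mass at least $\rho_j^2/C$. By Caccioppoli their planes differ by at most $C\eta_j$, and both planes pass within $C\eta_j\rho_j$ of the common point. Chains of bounded length now prove the claim.

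Let $\Gamma_W=P_W\cap S$, with polar angle $\theta_W$. Along $\Gamma_W\cap\{\rho_j/4\le d\le4\rho_j\}$, the piece $W$ has a locally constant multiplicity, possibly zero.

*Step 2: vertices and cutoffs.* On a great circle, $d$ is the minimum of at most $K$ distance functions. Their extreme values, and their values where two distinct ones cross, form a set of bounded cardinality. By avoiding these values, we find a constant $\beta>0$ and $r_j\in[\rho_j,\frac32\rho_j]$ with the following property. For $W\in\mathcal W_j\cup\mathcal W_{j-1}$, the function $d|_{\Gamma_W}$ is smooth with slope of modulus at least $\beta$ wherever $|d-r_j|\le\beta\rho_j$.

For $W\in\mathcal W_j$ and $q\in\Gamma_W\cap\{d=r_j\}$, take as many copies of $q$ as the multiplicity of $W$ there. These are the *vertices of level $j$*. Label each such vertex $v$ by $\vec P_v=\vec P_W$, oriented towards increasing $d$. There are at most $C$ vertices at each level, and none at level $0$.

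Fix a smooth step $g$, equal to $0$ on $(-\infty,-\frac14]$, with $g-\frac12$ odd. On $W$ near each crossing $q$, put
$$g_j=g\big((\theta_W-\theta_W(q))/\beta\rho_j\big),$$
using the orientation just chosen. Elsewhere on $\operatorname{spt}V\cap\{|t|<2c\rho_j\}$, put $g_j=1_{\{d>r_j\}}$. For small $\varepsilon$ these definitions fit together smoothly. Note that $g_0=0$.

*Step 3: chords.* Let $j<n$ and $W\in\mathcal W_j$. Consider an arc of $\Gamma_W\cap\{r_{j+1}<d<r_j\}$, of multiplicity $Q$. An end on $\{d=r_j\}$ already carries $Q$ vertices.

Near an end $q$ on $\{d=r_{j+1}\}$, we have $W=\sum_{W'\in\mathcal W_{j+1}}W\cap W'$. Suppose $W\cap W'$ has multiplicity $Q'>0$ there. Then $|P_W-P_{W'}|\le C\eta_j$, and $\Gamma_{W'}$ has a crossing $q'$ within $C\eta_j\rho_j$ of $q$. Assign $Q'$ copies of $q'$ to this end. Since also $W'=\sum_WW\cap W'$ near $q'$, every vertex of level $j+1$ is assigned exactly once.

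Join the vertices at the two ends, in any order, by $Q$ geodesic chords. Closed circles and arcs longer than $1$ are first subdivided into arcs of length between $\frac12$ and $1$. This is needed only for $j\le C$.

Each chord has length comparable to $\rho_j$. Its plane is within $C\eta_j$ of $P_W$, and its length equals its increment of $\theta_W$ up to $C\eta_j^2\rho_j=C\varepsilon^2$. Let $G_0$ be the net of all these chords.

*Step 4: length.* Let $\mu_0=\chi_{c\rho_n}\hat\mu$. By (2.1) and $(*)$, its mass is $\ell(V)+O(\varepsilon^2)$. Also $\int(1-g_n)\,d\mu_0\le C\rho_n$.

On $W\cap W'$ near $q'$, the two angles measured from $q'$ agree up to $C\eta_j^2\rho_j$. This follows from
$$\sin(\theta_W(x)-\theta_W(q'))=\frac{\langle\vec P_W,q'\wedge x\rangle}{|P_Wq'||P_Wx|},$$
because $q'\wedge x=\alpha\vec P_{W'}+O(\eta_j\rho_j)$ with $|\alpha|\le C\rho_j$.

Thus, up to $O(\eta_j^2)$, the function $g_{j+1}$ on $W\cap W'$ is a step function of $\theta_W$ centred at $\theta_W(q')$. Write it as the step centred at $\theta_W(q)$ plus a compactly supported correction. Apply (2.4) on $W$, and apply it to the corrections on the pieces $W\cap W'$. We find that $\int(g_{j+1}-g_j)\,d\mu_0$ is the total length of the chords of level $j$, up to $C\varepsilon^2$. Summing gives
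$$|L(G_0)-\ell(V)|\le Cn\varepsilon^2+C\rho_n\le C\varepsilon^{3/2}.$$

*Step 5: balance.* Each component $U$ of $S\cap\{d<r_j\}$ has diameter at most $C\rho_j$ and contains a point $p_U\in Z$. Say that a vertex of level $j$ belongs to $U$ if its inward side lies in $U$. Apply (2.2) and (2.5), taking for $f$ the part of $1-g_j$ belonging to $U$. This gives
$$\Big|\sum_{v\text{ belonging to }U}\vec P_v\Big|\le C\eta_j. \tag{6.1}$$

Let $\phi$ be as in the definition of $\|\partial G\|$. Consider a chord of level $j$ coming from an arc in $U$. In its contribution to $\partial G_0(\phi)$, subtract $\phi(p_U)$ at both ends. Then replace $\vec P_e$ at each end by the appropriately signed label of that vertex. The error is at most $C\eta_j\rho_j^{2/3}$. Subdivision points cancel with the same error.

A vertex $v$ of level $j+1<n$ belonging to $U'\subset U$ now contributes, from its two chords,
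$$\langle\vec P_v,\phi(p_U)-\phi(p_{U'})\rangle.$$
The vertices of level $n$ contribute at most $C\rho_n^{2/3}$. By (6.1),
$$\|\partial G_0\|\le C\sum_j\varepsilon\rho_j^{1/6}+C\rho_n^{2/3}\le C\varepsilon.$$

*Step 6: reducing the number of arcs.* For all but $C$ values of $j$, the number $\rho_j$ is small and no distance between points of $Z$ lies in $[\beta\rho_j/8,10\rho_j]$. At such a level, no arc has both ends on $\{d=r_{j+1}\}$. Indeed, $d$ would rise by at least $\beta\rho_j/2$ along the arc. But there $d$ is within $\beta\rho_j/8$ of the distance to a single point, which has no interior maximum.

The change in the number of vertices from one level to the next is twice the difference between the numbers of arcs with two outer ends and with two inner ends. Telescoping shows that, in total, only $C$ chords fail to join consecutive levels.

Keep these chords, and keep all chords of the first $C$ levels. The remaining chords form at most $C$ chains, each of length at most $1$ and running monotonically through the levels.

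Consider a chain starting at level $j_0$, and let $P$ be the plane of its first chord. Its chord of level $j$ has $|\vec P_e-\vec P|\le C\eta_j$. So the chain stays within
$$C\sum_{j\ge j_0}\eta_j\rho_j\le C\eta_{j_0}\rho_{j_0}$$
of $P$. The geodesic joining its ends therefore has plane within $C\eta_{j_0}$ of $P$.

Replace the chain by this geodesic. Comparing both lengths with the increment of the polar angle of $P$, we see that $L$ changes by at most $C\sum\eta_j^2\rho_j\le Cn\varepsilon^2$. The functional $\partial G_0$ changes in norm by at most $C\sum\eta_j\rho_j^{2/3}\le C\varepsilon$. Doing this for every chain gives $G$. ∎

## 7. A finite-dimensional inequality

We use three standard facts about bounded subanalytic sets [BM]: they are stable under projections and Boolean operations; they satisfy analytic curve selection; and subanalytic functions of one variable have Puiseux expansions.

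**Proposition 7.1.** *For each $N$ and $n$ there are a finite set $\mathcal L$ and constants $\alpha>1$ and $C$ such that every net with at most $n$ arcs satisfies*
$$\operatorname{dist}(L(G),\mathcal L)\le C\|\partial G\|^\alpha.$$

*Proof.* Parametrize an arc by its initial point, its unit tangent and its length in $[0,2]$. Adding arcs of length zero, we may assume there are exactly $n$ arcs. List the endpoints as $x_1,\dots,x_{2n}$. Give a final endpoint the weight $M_i=\vec P_e$ and an initial endpoint the weight $M_i=-\vec P_e$. Then $\sum M_i=0$.

For a nonempty proper set $J$ of indices, put
$$M_J=\sum_{i\in J}M_i,\qquad g_J=\min_{i\in J,\ j\notin J}|x_i-x_j|.$$
Testing with unit bivectors times $\min(\operatorname{dist}(\cdot,\{x_i\}_{i\in J}),g_J)^{2/3}$ gives $|M_J|g_J^{2/3}\le\|\partial G\|$. Consider the compact semianalytic set
$$X=\{(G,\epsilon):\ 0\le\epsilon\le1,\ \ |M_J|\,g_J^{2/3}\le\epsilon\text{ for all }J\}.$$

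Let $u\mapsto(G(u),\epsilon(u))\in X$, for small $u\ge0$, be analytic at $0$. The first variation of length is
$$L'=\sum_i\langle M_i,\phi_i\rangle,\qquad\phi_i=x_i\wedge x_i'.$$
Analyticity gives $|x_i'-x_j'|\le C\min(1,|x_i-x_j|/u)$. Hence
$$|\phi_i-\phi_j|\le Cu^{-2/3}|x_i-x_j|^{2/3}.$$

For fixed $u$, take a minimal spanning tree of the points $x_i$. Removing an edge $ij$ leaves a set $J\ni i$ of indices, and minimality gives $g_J=|x_i-x_j|$. Summation by parts on the tree yields
$$|L'(u)|=\Big|\sum_{\text{edges }ij}\langle M_J,\phi_i-\phi_j\rangle\Big|\le C\epsilon(u)u^{-2/3}. \tag{7.1}$$

Let $\mathcal L$ be the set of values of $L$ on $X\cap\{\epsilon=0\}$. By (7.1) and curve selection, $L$ is locally constant on this compact set. So $\mathcal L$ is finite.

The function
$$\Phi(\epsilon)=\max\{\operatorname{dist}(L(G),\mathcal L):(G,\epsilon)\in X\}$$
is subanalytic. Near $0$ it either vanishes or is asymptotic to $c\epsilon^\alpha$ with $c>0$. In the second case, select an analytic curve of maximizers with $\epsilon(0)=0$ and $\epsilon(u)>0$ for $u>0$. Since $\epsilon$ is increasing near $0$, integration of (7.1) gives
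$$\Phi(\epsilon(u))\le|L(u)-L(0)|\le C\epsilon(u)u^{1/3}.$$
Thus $\alpha>1$. This proves the estimate when $\|\partial G\|$ is small. Otherwise it is trivial. ∎

## 8. Proofs of the main theorems

*Proof of Theorem C.* Let $\mathcal D=\int(|x^\perp|^2+|H|^2)\,d\mu$. We may assume $\mathcal D$ is small. By the Hardy–Littlewood maximal inequality, there is $|t_0|<\frac14$ such that
$$\int_{|t-t_0|<\tau}(|x^\perp|^2+|H|^2)\,d\mu\le C\mathcal D\tau\qquad\text{for all }\tau>0.$$
Dilate so that $t_0=0$. By (2.1), this changes $\ell(V)$ by $O(\mathcal D)$.

Now $(*)$ holds, with a larger mass bound and $\varepsilon=C\sqrt{\mathcal D}\,|\log\mathcal D|$. If $\mathcal D=0$, it holds for every small $\varepsilon$. Propositions 6.1 and 7.1 give
$$\operatorname{dist}(\ell(V),\mathcal L)\le C\varepsilon^{\min(\alpha,3/2)}.$$
Any $\gamma$ with $1<2\gamma<\min(\alpha,\frac32)$ works. ∎

*Proof of Theorem A.* Take the point to be $0$. Monotonicity and Hölder's inequality give
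$$\mu(B_r)\le Cr^2,\qquad\int_{B_r}|H|^2\le Cr^{\beta},\quad\beta=2-4/p>0.$$
For large integers $j$, put
$$\ell_j=\int\chi(t+j)\,d\hat\mu,\qquad \mathcal D_j=e^{-\beta j}+\int_{|t+j|<2}\big(|\omega^\perp|^2+|x|^2|H|^2\big)\,d\hat\mu.$$

Use (2.1) with $f=1$ and $\zeta'=\chi(t+i)-\chi(t+j)$, where $i>j$. Its left side is bounded. Absorbing the mean curvature term shows that $\sum\mathcal D_j<\infty$. The same identity then shows that $\ell_j$ converges to some $\ell_\infty$, and that
$$\sum_{i\ge j+3}\mathcal D_i\le C\big(|\ell_j-\ell_\infty|+\mathcal D_j\big).$$

Apply Theorem C to the dilations of $V$. Since $\mathcal L$ is finite, $\ell_\infty\in\mathcal L$ and $|\ell_j-\ell_\infty|\le C\mathcal D_j^\gamma$ for large $j$. So the tails $F_j=\sum_{i\ge j}\mathcal D_i$ satisfy
$$F_j\le C(F_j-F_{j+3})^\gamma.$$
With $\delta=1-\frac1{2\gamma}>0$, this gives
$$\sqrt{\mathcal D_j}\le(F_j-F_{j+3})^{1/2}\le C(F_j-F_{j+3})F_j^{\delta-1}\le C(F_j^\delta-F_{j+3}^\delta).$$
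Hence $\sum\sqrt{\mathcal D_j}<\infty$, and therefore $\int|\omega^\perp|\,d\hat\mu<\infty$ near $0$.

For every $f\in C^1(S)$, identity (2.1) now shows that
$$\int f(\omega)\chi(t-t_0)\,d\hat\mu$$
converges as $t_0\to-\infty$. Its limit is the integral of $f$ over the link of any tangent cone. Thus all tangent cones have the same weight measure. They are rectifiable, so they coincide. ∎

*Proof of Theorem B.* The growth assumption bounds the mass of the blow-downs on $\{\frac14<|x|<4\}$. Repeat the preceding proof with $H=0$, replacing $t+j$ by $t-j$ and letting $t_0\to+\infty$. Only $|\ell_j-\ell_\infty|$ enters the argument, and Theorem C bounds it whatever its sign. ∎
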